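\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\Lat}{\mathcal B}
\newcommand{\Hs}{\mathcal H^{n-2}}
\newcommand{\eps}{\varepsilon}

\title[Clearing-out for dislocations]{Clearing-Out and Convergence of Dislocation Lines in Nonlinear Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a clearing-out theorem for minimizers of a geometrically nonlinear elastic energy with free dislocations, in every dimension: if the energy of a ball is a small fraction of that of one dislocation, its inner half contains no defect. The stored energy may be anisotropic, and no separation or regularity is imposed on the defects. In the line-tension regime we deduce that the defect sets of minimizers converge in the Hausdorff sense to a closed rectifiable set of codimension two, which is exactly the support of the limiting dislocation density.
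\end{abstract}

\maketitle

\section{Introduction}

Dislocation theory describes a crystal in equilibrium as a network of lines embedded in a perfect, slightly strained lattice. If $\eps$ is the lattice spacing, a single dislocation crossing a ball of radius $R$ in $\R^n$ stores an energy of order
\begin{equation}\label{e:one}
\eps^2R^{n-2}\log(R/\eps).
\end{equation}
An energy bound of this size does not by itself justify the picture. In three dimensions a much smaller budget suffices to scatter small loops, cavities or rotated grains all over the ball. These defects are invisible in the weak limit of the dislocation density, and excluding them is a regularity problem for minimizers.

In this paper we solve this problem in the interior of the body. We show that a minimizer has energy at least of order \eqref{e:one} around each of its defects, at every scale (Theorem~\ref{t:main}). We also show that, in the line-tension regime, defects accumulate only on lines carrying a nonzero Burgers vector (Theorem~\ref{t:limit}).

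\subsection{Background and motivation}

For Ginzburg--Landau vortices the corresponding statement is the $\eta$-compactness, or clearing-out, theorem of Rivi\`ere \cite{Ri} and Lin and Rivi\`ere \cite{LR}, extended to critical points in \cite{BBO}. Canevari \cite{Ca} proved a version for line defects in nematics, and Canevari, Fu and Wang \cite{CFW} treated more general vacuum manifolds in three dimensions. Anisotropic functionals with bounded energy, which leaves no room for line defects, are studied in \cite{CL}. In all these works the energy controls the full gradient.

The variational theory of dislocations has mainly dealt with the convergence of energies. In the plane we mention \cite{GLP,MSZ} for well-separated dislocations and \cite{DGP,Gi} for linear models without separation. Lauteri and Luckhaus \cite{LL} introduced a nonlinear planar model with an arbitrary defect set and proved the Read--Shockley law for it; see also \cite{FGS,CoSp}. In three dimensions, line-tension limits were obtained in \cite{CGO,GMS} for dilute dislocations. These results identify weak limits, but do not locate the defects of a minimizer. We know of no clearing-out theorem for three-dimensional elasticity, even linearized.

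There are two obstacles. No monotonicity formula at the scale $R^{n-2}$ is available. Moreover, once defects are present the energy does not control the $L^2$ distance of the strain from a single rotation: a rotated grain of radius $s$ costs $\eps s^{n-1}$, while it contributes $s^n$ to the square of that distance.

\subsection{The geometric model}

Let $n\ge2$, let $\Lat\subset\R^n$ be a lattice of rank $n$, and let $\Xi$ be a basis of its dual lattice. A \emph{configuration} in an open set $\Omega\subset\R^n$ consists of a relatively closed defect set $S\subset\Omega$ and a map
\[
u\in W^{1,2}_{\rm loc}(\Omega\setminus S;\R^n/\eps\Lat),
\]
which assigns lattice coordinates to the points of the body. Thus $\nabla u$ is curl-free outside $S$, and its circulations, the Burgers vectors, belong to $\eps\Lat$. Fix $\sigma\in[0,1]$, write $d_S:=\dist(\cdot,S)$, and set
\[
\F_\eps(u,S;U):=\int_{U\cap\{d_S>\sigma\eps\}}W(\nabla u)\,dx+\big|U\cap\{d_S<\eps\}\big| .
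\]
The \emph{strain} is the field $A$ equal to $\nabla u$ on $\{d_S>\sigma\eps\}$ and to $0$ elsewhere. We assume that $W$ is of class $C^2$ near $\SO(n)$ and that, with $\operatorname{d}(X):=\dist(X,\SO(n))$,
\begin{equation}\label{e:W}
c_0^{-1}\operatorname{d}(X)^2\le W(X)\le c_0\operatorname{d}(X)^2,\qquad
|W(X+Y)-W(X)|\le c_0\big(\operatorname{d}(X)+|Y|\big)|Y| .
\end{equation}
For $\sigma=1$ and $W=\operatorname{d}^2$ this is the energy of \cite{LL}, with Burgers vectors in a fixed lattice.

A configuration with locally finite energy is a \emph{minimizer} if $\F_\eps(u,S;U)\le\F_\eps(u',S';U)$ whenever $U\Subset\Omega$ is open and $(u',S')$ agrees with $(u,S)$ outside a compact set whose closed $\eps$-neighborhood lies in $U$. For $\sigma=0$ and quasiconvex $W$, minimizers with given exterior data exist by the direct method. No convexity is used below.

\subsection{Main results}

Constants depend only on $n$, $\Lat$ and $W$, unless a subscript indicates otherwise.

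\begin{theorem}\label{t:main}
There exist $\eta,C>0$ with the following property. Let $(u,S)$ be a minimizer in $B_R$, with $R\ge4\eps$, such that
\[
\F_\eps(u,S;B_R)\le\eta\,\eps^2R^{n-2}\log(R/\eps).
\]
Then $S\cap B_{R/2}=\emptyset$. Moreover, for $x\in B_{R/2}$ and $\eps\le r\le R/2$,
\begin{equation}\label{e:morrey}
\F_\eps(u,S;B_r(x))\le C(r/R)^{n-1}\F_\eps(u,S;B_R).
\end{equation}
\end{theorem}

\begin{theorem}\label{t:limit}
Let $\eps_j\to0$ and let $(u_j,S_j)$ be minimizers of $\F_{\eps_j}$ in $\Omega$, with strains $A_j$ and
\[
\F_{\eps_j}(u_j,S_j;\Omega)\le M\eps_j^2|\log\eps_j| .
\]
Along a subsequence, $\eps_j^{-1}\curl A_j$ converges in distributions to a measure $\mu$ with $|\mu|(\Omega)\le CM$, and the following hold for $\Sigma:=\Omega\cap\spt\mu$.
\begin{enumerate}
\item[(i)] The sets $S_j$ converge to $\Sigma$ locally in the Hausdorff sense: every neighborhood of a point of $\Sigma$ meets $S_j$ for large $j$, and every compact subset of $\Omega\setminus\Sigma$ is disjoint from $S_j$ for large $j$.
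\item[(ii)] The set $\Sigma$ is countably $\Hs$-rectifiable and $\Hs\llcorner\Sigma\le C|\mu|$. For each $\xi\in\Xi$, the Hodge dual of $\xi\cdot\mu$ is an integer rectifiable current without boundary in $\Omega$.
\end{enumerate}
\end{theorem}

For $n=3$ this means that $\mu=\mathbf b\otimes\mathbf t\,\mathcal H^1\llcorner\Sigma$, where $\mathbf t$ is the unit tangent and $\mathbf b\in\Lat\setminus\{0\}$. We do not address the behavior at $\partial\Omega$, nor the minimality of $\mu$ for a line tension.

\subsection{Ideas of the proof}

In Section~\ref{s:potentials} we introduce a number $b$ which measures, in lattice units, the distance of the strain from a gradient in a cube.

In Section~\ref{s:log} we bound $b$ by the rescaled energy divided by a logarithm. The main step is that a power $b^\alpha$ with $\alpha<1$ contracts from one scale to the next, up to elastic terms. The scheme of summing a one-step contraction, with the constants absorbed by quantization, is that of the planar estimate of \cite{LL}, as formulated by Corica and Spadaro \cite[Section~5]{CoSp}. The concave power replaces the planar foliations used there. We then split the strain into an $L^2$ part and a $W^{1,1}$ part, after which the ball construction of Jerrard \cite{Je} and Sandier \cite{Sa} applies on two-dimensional slices.

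In Section~\ref{s:cacc} we construct a competitor which terminates all defects within a thin shell, at a cost comparable to the energy of the shell. This gives a hybrid inequality of the kind used for liquid crystals by Hardt, Kinderlehrer and Lin \cite{HKL}. In Section~\ref{s:proofs} we combine it with the regularity of linear elasticity. The resulting decay of the energy takes the place of a monotonicity formula.

\section{Local potentials}\label{s:potentials}

By scaling we take $\eps=1$ until the proof of Theorem~\ref{t:limit}. We write $\F(U)=\int_Ue\,dx$ for the energy of the given configuration, and $X\lesssim Y$ for $X\le CY$. The side of a cube $D$, or the radius of a ball $D$, is denoted by $\ell_D$, and $\lambda D$ is the concentric dilate. We fix
\[
q:=\frac{2n}{2n-1}\in(1,2),\qquad \alpha:=\frac{n-1}{n}\,q\in(0,1).
\]
Set
\[
N:=\{d_S<3\},\quad \chi:=\min\{1,(d_S-1)_+\},\quad \widetilde A:=\chi A,\quad Z:=(1+|A|)\mathbf 1_N,\quad \bar e:=e+\mathbf 1_N .
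\]
We have $\curl\widetilde A=\nabla\chi\wedge\nabla u$ and $\operatorname{d}(A)^2\lesssim e$. Hence
\begin{equation}\label{e:basic}
|A-\widetilde A|+|\curl\widetilde A|\lesssim Z\le Z^2\lesssim\bar e,\qquad
\int_U\bar e\lesssim\F(\{\dist(\cdot,U)<4\}),
\end{equation}
where the last bound follows by taking a maximal $2$-separated subset of $S\cap\{\dist(\cdot,U)<3\}$.

We use two known results on a cube or a ball $D$. The first is the rigidity estimate of Friesecke, James and M\"uller \cite{FJM} (see \cite[Section~2.4]{CoSc} for $p\neq2$): for $1<p<\infty$ and $w\in W^{1,p}(D;\R^n)$,
\begin{equation}\label{e:FJM}
\min_{Q\in\SO(n)}\|\nabla w-Q\|_{L^p(D)}\le C_p\|\operatorname{d}(\nabla w)\|_{L^p(D)} .
\end{equation}
The second is the Poincar\'e lemma in negative norms \cite{CM}: for every matrix field $X\in L^q(D)$,
\begin{equation}\label{e:Poinc}
\min_{w\in W^{1,q}(D;\R^n)}\|X-\nabla w\|_{L^q(D)}\lesssim\|\curl X\|_{W^{-1,q}(D)} .
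\end{equation}
Here the last norm is dual to $\|\nabla\zeta\|_{L^{2n}}$ on $W^{1,2n}_0(D)\subset C^{0,1/2}$.

For $\ell_D\ge1$ and $w\in W^{1,q}(D;\R^n)$ we define
\[
b(w;D):=\ell_D\Big(\fint_D\big(|A-\nabla w|+Z\big)^q\Big)^{1/q}.
\]
We call $w$ a \emph{$\beta$-potential} on $D$ if
\[
b(w;D)\le\beta\qquad\text{and}\qquad\fint_D\big|\chi\exp(2\pi i\,\xi\cdot u)-\exp(2\pi i\,\xi\cdot w)\big|\le\beta\quad\text{for all }\xi\in\Xi .
\]
Two cubes \emph{touch} if their closures intersect.

\begin{lemma}\label{l:pot}
\begin{enumerate}
\item[(i)] After the addition of a constant, every $w$ is a $Cb(w;D)$-potential on $D$.
\item[(ii)] Let $I,J$ be touching cubes with $\frac12\le\ell_I/\ell_J\le2$, and let $w,w'$ be $\beta$-potentials on $3I$ and $3J$. Then there is $\lambda\in\Lat$ such that
\[
\Big(\fint_{3I\cap3J}\big(|w-w'-\lambda|+\ell_I|\nabla w-\nabla w'|\big)^q\Big)^{1/q}\lesssim\beta .
\]
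\end{enumerate}
\end{lemma}

\begin{proof}
The function $z:=\chi\exp(2\pi i\,\xi\cdot(u-w))$ satisfies
\begin{equation}\label{e:phase}
|\nabla z|\lesssim|A-\nabla w|+Z,\qquad 0\le1-|z|\le Z .
\end{equation}
By Poincar\'e's inequality it is within $Cb(w;D)$, in mean, of a constant of modulus one. Adding a vector to $w$ makes these $n$ constants equal to $1$, which proves (i).

In (ii) the gradient bound is the triangle inequality. Hence $w-w'$ is within $C\beta$ of a constant vector $c$ in $L^q$ mean. The second condition on the potentials gives $|\exp(2\pi i\,\xi\cdot c)-1|\lesssim\beta$ for all $\xi\in\Xi$, so that $\dist(c,\Lat)\lesssim\beta$.
\end{proof}

\begin{lemma}\label{l:unit}
Let $I$ be a cube with $1\le\ell_I\le K$. If $3I\cap N=\emptyset$, then $u$ has a lifting to $\R^n$ on $3I$, which is a $0$-potential. Otherwise $\int_{5I}\bar e\gtrsim1$. In both cases
\[
\min_{Q\in\SO(n)}\int_{3I}\big(|A-Q|+Z\big)^2\le C_K\int_{5I}\bar e .
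\]
\end{lemma}

\begin{proof}
In the first case the lifting exists by \cite{BZ}, and we apply \eqref{e:FJM} with $p=2$. In the second case $|N\cap5I|\gtrsim1$, because $N$ is a union of balls of radius $3$, and we use $|A|^2\lesssim1+\bar e$.
\end{proof}

\section{Logarithmic estimate}\label{s:log}

This section concerns arbitrary configurations. For a cube $I$ with $\ell_I\ge1$ we set
\[
b(I):=\min_wb(w;3I),\qquad m(I):=\ell_I^{2-n}\int_{60I}\bar e,\qquad L(\ell,m):=\log\Big(2+\frac{\ell}{1+m}\Big).
\]

\begin{theorem}\label{t:log}
Let $I_0$ be a cube of side $\ell\ge1$ with $60I_0\Subset\Omega$, and let $m:=m(I_0)$ and $L:=L(\ell,m)$. For every $\zeta\in C^{0,1/4}(\R^n)$ vanishing outside $3I_0$,
\begin{equation}\label{e:jac}
\Big|\int\zeta\curl\widetilde A\Big|\lesssim\frac{m\,\ell^{n-2}}{L}\Big(\|\zeta\|_\infty+\frac{\ell^{1/4}[\zeta]_{1/4}}{L}\Big).
\end{equation}
Moreover,
\begin{equation}\label{e:log}
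b(I_0)\lesssim m/L .
\end{equation}
\end{theorem}

Let $P$ be the cube concentric with $I_0$ whose side $r\in[6\ell,12\ell)$ is a power of two, and let $E:=\int_{5P}\bar e\le m\ell^{n-2}$. We use the dyadic grid generated by $P$. Let $\mathcal D$ be the family of its cubes $I$ with $\ell_I\ge1$ and $5I\subset5P$. For $I\in\mathcal D$ set
\[
a(I):=\ell_I\Big(\fint_{3I}\bar e^{\,q/2}\Big)^{1/q},\qquad o(I):=\min_{Q\in\SO(n)}b(x\mapsto Qx;3I).
\]
By \eqref{e:FJM},
\begin{equation}\label{e:oab}
b(I)\le o(I)\lesssim a(I)+b(I).
\end{equation}
Let $g^q$ be the Hardy--Littlewood maximal function of $\bar e^{\,q/2}\mathbf 1_{5P}$. Then $\int g^2\lesssim E$, since $q<2$, and $a(I)\lesssim\ell_Ig$ on $I$. Summing a geometric series over the dyadic numbers $s$, we get for every $c>0$
\begin{equation}\label{e:suma}
\sum_{I\in\mathcal D,\ a(I)\ge c}a(I)^\alpha\ell_I^{n-2}\lesssim\int\sum_{s\gtrsim c/g}(sg)^\alpha s^{-2}\,dx\le C_cE .
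\end{equation}

\subsection{Summation over the scales}

\begin{lemma}\label{l:sum}
We have $\sum_{I\in\mathcal D}b(I)^\alpha\ell_I^{n-2}\lesssim E$.
\end{lemma}

\begin{proof}
Let $K\ge2$ be a power of two, to be chosen. Given $I\in\mathcal D$ with $\ell_I\ge K$, let $J$ run over the dyadic cubes of side $s:=\ell_I/K$ contained in $3I$. These cubes belong to $\mathcal D$. The implicit constants in Steps 1 and 2 do not depend on $K$.

\medskip
\noindent\emph{Step 1: a contraction for the oscillation.} We claim that
\begin{equation}\label{e:step1}
o(I)^\alpha\lesssim K^{\alpha+1-n}\sum_Jo(J)^\alpha .
\end{equation}
Let $Q_J$ be optimal for $o(J)$, and let $X:=\sum_JQ_J\mathbf 1_J$. For touching cubes $|Q_J-Q_{J'}|\lesssim(o(J)+o(J'))/s$. Since $t\mapsto t^\alpha$ is subadditive, for every $Q$ the total variation of $|X-Q|^\alpha$ in $3I$ is at most $CV$, where
\[
V:=s^{n-1-\alpha}\sum_Jo(J)^\alpha .
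\]
Joining pairs of points by $n$ segments parallel to the axes, we also get
\[
\fint_{3I}\fint_{3I}|X(x)-X(y)|^\alpha\,dx\,dy\lesssim\ell_I^{1-n}V .
\]
Thus some value $Q$ of $X$ satisfies $\fint_{3I}|X-Q|^\alpha\lesssim\ell_I^{1-n}V$. Since $q/\alpha=n/(n-1)$, the Sobolev inequality for $|X-Q|^\alpha$ gives
\[
\ell_I^\alpha\Big(\fint_{3I}|X-Q|^q\Big)^{\alpha/q}\lesssim\ell_I^{\alpha+1-n}V=K^{\alpha+1-n}\sum_Jo(J)^\alpha .
\]
Moreover, as $\alpha<q$,
\begin{equation}\label{e:within}
\ell_I^\alpha\Big(\fint_{3I}(|A-X|+Z)^q\Big)^{\alpha/q}\lesssim\Big(K^{q-n}\sum_Jo(J)^q\Big)^{\alpha/q}\le K^{\alpha+1-n}\sum_Jo(J)^\alpha ,
\end{equation}
and \eqref{e:step1} follows.

\medskip
\noindent\emph{Step 2: quantization.} We claim that there is $\kappa_0>0$ such that
\begin{equation}\label{e:step2}
\max_Jb(J)\le\kappa_0\quad\Longrightarrow\quad b(I)^\alpha\lesssim K^{\alpha+1-n}\sum_Jb(J)^\alpha .
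\end{equation}
Choose $Cb(J)$-potentials $w_J$ on $3J$, and for touching cubes let $\lambda_{JJ'}\in\Lat$ be given by Lemma~\ref{l:pot}(ii). For three pairwise touching cubes, the lattice vectors $\lambda_{JJ'}+\lambda_{J'J}$ and $\lambda_{JJ'}+\lambda_{J'J''}+\lambda_{J''J}$ have length $O(\kappa_0)$. They therefore vanish if $\kappa_0$ is small. The nerve of the closed cubes $J$ is simply connected, so after adding lattice vectors to the $w_J$ we may assume that all $\lambda_{JJ'}$ vanish.

Let $(\psi_J)$ be a partition of unity on $3I$ subordinate to the cubes $2J$, with $|\nabla\psi_J|\lesssim1/s$, and let $w:=\sum_J\psi_Jw_J$. On each cube $J'$,
\[
\nabla w-A=\sum_J\psi_J(\nabla w_J-A)+\sum_J(w_J-w_{J'})\otimes\nabla\psi_J .
\]
Hence $b(w;3I)^q\lesssim K^{q-n}\sum_Jb(J)^q$, and we obtain \eqref{e:step2} as in \eqref{e:within}.

\medskip
\noindent\emph{Step 3: conclusion.} Define $c>0$ by $(3K)^nc^\alpha=\kappa_0^\alpha$. If some $b(J)$ exceeds $\kappa_0$, then $\sum_{a(J)<c}a(J)^\alpha\le\sum_Jb(J)^\alpha$. Using \eqref{e:oab} and \eqref{e:step1} in this case, and \eqref{e:step2} otherwise, we always have
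\[
b(I)^\alpha\ell_I^{n-2}\le CK^{\alpha-1}\sum_J\big(b(J)^\alpha+a(J)^\alpha\mathbf 1_{\{a(J)\ge c\}}\big)\ell_J^{n-2},
\]
with $C$ independent of $K$. Each $J$ occurs for at most $3^n$ cubes $I$. We fix $K$ with $3^nCK^{\alpha-1}\le\frac12$. For cubes with $\ell_I<K$, Lemma~\ref{l:unit} gives $b(I)^\alpha\le C_K\int_{5I}\bar e$. It remains to sum over the finite family $\mathcal D$, absorb the terms $b(J)^\alpha$, and use \eqref{e:suma}.
\end{proof}

\subsection{Decomposition of the strain}

The next proof thresholds the Haar expansion of $A$, a device used for $BV$ functions in \cite{CDPX}.

\begin{lemma}\label{l:dec}
There is $G\in W^{1,1}(P;\R^{n\times n})$ such that $\int_P\big(|\widetilde A-G|^2+|\nabla G|\big)\lesssim E$.
\end{lemma}

\begin{proof}
By \eqref{e:basic} and smooth approximation, it suffices to find a bounded $G\in BV$ with $\int_P|A-G|^2+|DG|(P)\lesssim E$. Call a dyadic cube $I\subset P$ with $\ell_I\ge2$ \emph{flat} if $o(I)\le1$, and \emph{rough} otherwise. By \eqref{e:oab}, \eqref{e:suma} and Lemma~\ref{l:sum},
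\begin{equation}\label{e:rough}
\sum_{I\text{ rough}}\ell_I^{n-2}\lesssim E .
\end{equation}
Let $A_I$ be the mean of $A$ on $I$, and let $\Delta_I:=\sum_J(A_J-A_I)\mathbf 1_J$, where $J$ runs over the children of $I$. Set
\[
G:=A_P+\sum_{I\text{ rough}}\Delta_I,\qquad f:=\sum_{I\text{ flat}}\Delta_I .
\]
On a unit cube $J$ we have $A-G-f=A-A_J$. Hence $\int_P|A-G-f|^2\lesssim E$ by Lemma~\ref{l:unit}.

We next bound $f$. Let $g_1(x)$ be the largest value of $o(I)/\ell_I$ among the flat cubes containing $x$, or $0$ if there is none. On a flat cube $o(I)\lesssim a(I)+\min\{b(I),1\}$, so that
\[
\int_Pg_1^2\lesssim\int g^2+\sum_{I\in\mathcal D}b(I)^\alpha\ell_I^{n-2}\lesssim E .
\]
On any dyadic $I\subset P$, the function $f-f_I$ is a martingale transform of $A-A_I$. Such transforms are bounded in $L^q$ \cite{Bu}, so $\fint_I|f-f_I|\lesssim o(I)/\ell_I$. Applying this on the maximal flat cubes contained in an arbitrary dyadic $I$, we find $\fint_I|f-f_I|\lesssim\fint_Ig_1$. Thus the dyadic sharp function of $f$ is bounded by a multiple of the maximal function of $g_1$. Since $f_P=0$, the Fefferman--Stein inequality \cite{FS} gives $\int_P|f|^2\lesssim E$.

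Finally, we estimate the jump of $G$ across the common face of two unit cubes $I^+_0$ and $I^-_0$. Let $I_k^\pm$ be their ancestors of side $2^k$, and let $k_*$ be the first level at which these coincide. Set
\[
d_k:=A_{I_k^+}-A_{I_k^-},\qquad \delta_k^\pm:=A_{I_{k-1}^\pm}-A_{I_k^\pm},
\]
so that $\delta_k^+-\delta_k^-=d_{k-1}-d_k$. The jump equals
\[
\sum_{k=1}^{k_*}\big(\mathbf 1_{\{I_k^+\text{ rough}\}}\delta_k^+-\mathbf 1_{\{I_k^-\text{ rough}\}}\delta_k^-\big).
\]
If one of $I_k^\pm$ is flat, its triple contains both cubes, and $|\delta_k^\pm|+|d_{k-1}|+|d_k|\lesssim2^{-k}$. On a maximal interval $[k_1,k_2]$ of levels at which both are rough, the sum telescopes to $d_{k_1-1}-d_{k_2}$. We also have $d_{k_*}=0$ and $|d_0|\lesssim1+o(I_0^+)^2$. Hence the jump is at most
\[
Co(I_0^+)^2+C\sum\big\{2^{-k}:1\le k\le k_*,\ I_k^+\text{ or }I_k^-\text{ is rough}\big\}.
\]
A rough cube $I$ appears here only for the $O(\ell_I^{n-1})$ unit faces lying on the boundaries of its children. Summing over the faces, Lemma~\ref{l:unit} and \eqref{e:rough} give $|DG|(P)\lesssim E$.
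\end{proof}

\subsection{Proof of Theorem~\ref{t:log}}

Let $\Lambda:=\ell/(1+m)$, so that $\Lambda\le r$ and $E\le r^{n-1}/\Lambda$. Since $\int_P|\curl\widetilde A|\lesssim E$, in proving \eqref{e:jac} we may assume that $\Lambda$ is large. We first show that, for Lipschitz $\zeta$ supported in $\frac34P$,
\begin{equation}\label{e:lip}
\Big|\int\zeta\curl\widetilde A\Big|\lesssim E\Big(\frac{\|\zeta\|_\infty}{\log\Lambda}+\Lambda^{-1/(2n)}r\|\nabla\zeta\|_\infty\Big).
\end{equation}
As in the Jacobian estimate of \cite{JS}, we fix a component of the curl and slice $P$ into squares $P_y$ parallel to the corresponding coordinate plane. Set
\[
\omega:=|\widetilde A-G|^2+|\nabla G|+\bar e,\qquad E_y:=\int_{P_y}\omega .
\]
Then $\int E_y\,dy\lesssim E$. (For $n=2$ there is one slice.)

Suppose that $E_y\le r\Lambda^{-1/2}$. The unit neighborhood of $\{d_S\le2\}$ lies in $N$, so $P_y\cap\{d_S\le2\}$ is covered by $CE_y$ unit discs. We merge them into disjoint discs without increasing the sum of the radii. We then dilate all discs about their centers at unit exponential rate, merging them whenever they touch, and stop at time $\frac14\log\Lambda$. The final radii add up to at most $Cr\Lambda^{-1/4}$, so every final disc which meets $\spt\zeta$ lies in $P_y$.

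Let $D\subset P_y$ be a disc of radius $s$ occurring in this process, and let $c(D):=\int_D\curl\widetilde A$. For almost every slice and time, $c(D)$ is the circulation of $\nabla u$ along $\partial D$, so $c(D)\in\Lat$. Constant fields have zero circulation, and therefore
\[
|c(D)|\le\int_{\partial D}|\widetilde A-G|+2\pi s\int_{\partial D}|\nabla G| .
\]
Since $|c(D)|^2\gtrsim|c(D)|$, it follows that $\int_{\partial D}\omega\gtrsim|c(D)|/s$. The annuli swept by the discs are disjoint and $c$ is additive under merging. Hence $\int_D\omega\gtrsim|c(D)|\log\Lambda$ for every final disc $D\subset P_y$. Replacing $\zeta$ on each such disc by its value at the center, we obtain
\[
\Big|\int_{P_y}\zeta\curl\widetilde A\Big|\lesssim E_y\Big(\frac{\|\zeta\|_\infty}{\log\Lambda}+\Lambda^{-1/4}r\|\nabla\zeta\|_\infty\Big).
\]

The union $U$ of the remaining slices has measure $|U|\lesssim rE\Lambda^{1/2}\le r^n\Lambda^{-1/2}$. On these slices we integrate by parts. By the H\"older and Sobolev--Poincar\'e inequalities, their contribution is at most
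\[
C\|\nabla\zeta\|_\infty\int_U|\widetilde A-G_P|\lesssim\|\nabla\zeta\|_\infty\big(E^{1/2}|U|^{1/2}+E|U|^{1/n}\big)\lesssim E\Lambda^{-1/(2n)}r\|\nabla\zeta\|_\infty .
\]
This proves \eqref{e:lip}. To get \eqref{e:jac}, apply \eqref{e:lip} to the mollification of $\zeta$ at scale $r\Lambda^{-1/(2n)}/8$, and bound the remainder by means of $\int_P|\curl\widetilde A|\lesssim E$. The seminorm $\ell^{1/4}[\zeta]_{1/4}$ then appears with the factor $E\Lambda^{-1/(8n)}\lesssim E/L^2$.

By \eqref{e:jac} and Morrey's inequality, $\|\curl\widetilde A\|_{W^{-1,q}(3I_0)}\lesssim\ell^{n-3/2}m/L$. Moreover $\|Z\|_{L^q(3I_0)}\lesssim E$, because this norm is at most $CE^{1/q}$ and vanishes unless $E\gtrsim1$. Since $1-n/q=\frac32-n$, estimate \eqref{e:Poinc} gives $b(I_0)\lesssim m/L+m\ell^{-1/2}\lesssim m/L$. \qed

\section{A Caccioppoli inequality}\label{s:cacc}

\begin{proposition}\label{p:cacc}
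For every $\delta\in(0,\frac1{100})$ there are $\beta_\delta,r_\delta,C_\delta>0$ with the following property. Let $(u,S)$ be a minimizer in $\Omega\supset B_r$, with $r\ge r_\delta$, and let $b(w;B_r)\le\beta_\delta$. Then, for every affine map $p$ with $\nabla p\in\SO(n)$,
\[
\F(B_{r/2})\le C\delta\,\F(B_r)+C_\delta r^{n-2}\Big(b(w;B_r)+\fint_{B_r}|w-p|\Big)^2,
\]
where $C$ does not depend on $\delta$.
\end{proposition}

\begin{proof}
Let $h:=\delta r$. Choose $\rho\in[0.6r,0.8r]$ such that the shell $\mathcal A:=\{||x|-\rho|<3h\}$ satisfies $\F(\mathcal A)\lesssim\delta\F(B_r)$. A small constant $\kappa>0$, independent of $\delta$, is fixed in Step~3.

\medskip
\noindent\emph{Step 1: a Whitney decomposition.} Let $d(x):=\min\{h,(\rho-|x|)_+\}$ and let $\tau>0$ be a small dimensional constant. Among the dyadic cubes with $\ell_I=1$ or $1\le\ell_I\le\tau\inf_Id$, consider the maximal ones whose closure meets $\overline B_\rho$. They have the following standard properties. The sides of touching cubes differ at most by a factor $2$, and the cubes $60I$ have bounded overlap. We have $\tau d\le3\ell_I$ on $3I$, and $\tau d\ge\ell_I$ on $I$ if $\ell_I\ge2$.

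Call $I$ \emph{inner} if $I\subset B_{\rho-h}$, and \emph{outer} otherwise. For $r_\delta$ large, inner cubes have sides comparable to $h$ and at least $4$, while \eqref{e:basic} gives $\sum_{I\text{ outer}}m(I)\ell_I^{n-2}\lesssim\F(\mathcal A)$. Let $k(I,J)$ be the distance in the graph of touching cubes. For all $I$ define
\[
m_I:=\max_{J\text{ outer}}\Gamma^{-k(I,J)}m(J),\qquad \beta_I:=\frac{m_I}{L(\ell_I,m_I)} .
\]
At most $C^k$ cubes are at distance $k$ from $J$, and their sides are at most $2^k\ell_J$. Hence, if $\Gamma$ is a large dimensional constant,
\begin{equation}\label{e:budget}
\sum_Im_I\ell_I^{n-2}\lesssim\F(\mathcal A).
\end{equation}
The numbers $m_I$ of touching cubes are comparable, and so are the numbers $\beta_I$.

\medskip
\noindent\emph{Step 2: local maps.} For outer $I$, Theorem~\ref{t:log} and Lemma~\ref{l:pot} provide a $C\beta_I$-potential $w_I$ on $3I$. If $3I\cap N=\emptyset$, we take a lifting of $u$. By \eqref{e:FJM} there is $Q_I\in\SO(n)$ with
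\[
\fint_{3I}|\nabla w_I-Q_I|\lesssim(\sqrt{m_I}+\beta_I)/\ell_I .
\]
For inner $I$ we take $w_I:=w$. After adding the same constant to $w$ and $p$, this is a $\beta'$-potential on all the corresponding cubes $3I$, with $\beta':=C_\delta b(w;B_r)$. We choose $\beta_\delta$ so that $\beta'\le\kappa$. Put $\gamma_I:=\beta_I+\beta'$ if $I$ is inner or touches an inner cube, and $\gamma_I:=\beta_I$ otherwise.

Let $\varphi$ be an even mollifier supported in $B_1$, let $t:=\tau d/12$, and set
\[
Tv(x):=\int v(x+t(x)z)\varphi(z)\,dz .
\]
The operator $T$ fixes affine maps and is the identity outside $B_\rho$. The values of $Tv$ on $2I$ depend only on those of $v$ on $3I$. Where $t>0$, the quantities $|Tv|$ and $|\nabla Tv|$ are bounded by constant multiples of the means of $|v|$ and $|\nabla v|$ on $B_{t(x)}(x)$. On $2I$ define
\[
v_I(x):=\begin{cases}Q_Ix&\text{if $I$ is outer and }m_I>\log^2(2+\ell_I),\\ Tw_I(x)&\text{otherwise.}\end{cases}
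\]
Note that $1<\sqrt{m_I}\le\beta_I$ if $m_I>\log^2(2+\ell_I)$, and that $\beta_I\lesssim\sqrt{m_I}$ otherwise. Therefore, if $\ell_I\ge2$ and $J$ touches $I$,
\begin{equation}\label{e:local}
|\nabla v_I-\nabla v_J|\lesssim\frac{\gamma_I}{\ell_I}\ \text{ on }I\cap2J,\qquad
|\nabla v_I-Q_I|\lesssim\frac{\sqrt{m_I}}{\ell_I}\ \text{ on $I$ if $I$ is outer.}
\end{equation}
On inner cubes $T$ is the convolution at scale $\tau h/12$, so that $|\nabla v_I-\nabla p|\le C_\delta r^{-1}\fint_{B_r}|w-p|$ there. Together with \eqref{e:budget} this gives
\begin{equation}\label{e:pieces}
\sum_{\ell_I\ge2}\int_I\operatorname{d}(\nabla v_I)^2\le C\F(\mathcal A)+C_\delta r^{n-2}\Big(\fint_{B_r}|w-p|\Big)^2 .
\end{equation}

\medskip
\noindent\emph{Step 3: the competitor.} Call a cube \emph{wild} if it is outer and $\beta_I>\kappa$, and \emph{tame} otherwise. Call it \emph{quiet} if it is tame and touches only tame cubes. We fix $\kappa<1$ so small that two properties hold.

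First, $3I\cap N=\emptyset$ for tame cubes of side at most $2$. This is possible by Lemma~\ref{l:unit}. Second, if $I,J$ are touching tame cubes and $\ell_I\ge2$, then $\exp(2\pi i\,\xi\cdot(v_J-v_I))$ has positive real part on $I\cap2J$. This is possible because Lemma~\ref{l:pot}(ii) gives $\lambda\in\Lat$ with
\begin{equation}\label{e:match}
|v_I-v_J-\lambda|\lesssim\min\{\kappa,\gamma_I\}\quad\text{on }I\cap2J .
\end{equation}
A cube which is not quiet satisfies $m_I\gtrsim\beta_I\gtrsim1$, and hence $\gamma_I\lesssim\beta_I$.

We join the maps $v_I$ across layers of width $s_I$, by means of cutoff functions $\psi_I$:
\[
s_I:=\frac{\ell_I}{10\min\{\ell_I,1+\beta_I\}},\qquad\psi_I:=\Big(1-\frac{\dist(\cdot,I)}{s_I}\Big)_+ .
\]
The support of $\psi_I$ lies in $2I$ and meets only cubes touching $I$. Let $z_I:=1$ for tame $I$. For wild $I$, let the $z_I$ be independent and uniformly distributed in the complex unit disc. This randomization is a form of the averaging device of \cite{HKL}. Set
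\[
V_\xi:=\sum_I\psi_Iz_I\exp(2\pi i\,\xi\cdot v_I),\qquad\xi\in\Xi ,
\]
and fix a dimensional constant $C_1$ with $|V_\xi|\le C_1$.

The new defects are placed as follows. Let $O_I$ be the set of points of $\overline I$ within distance $Cs_I$ of $\partial I$, with $C$ so large that the other cutoff functions vanish on $I\setminus O_I$. Define
\[
S_I:=\begin{cases}\emptyset&\text{if $I$ is quiet},\\ \overline I&\text{if $I$ is not quiet and }\ell_I\le8,\\ O_I\cap\{\min_\xi|V_\xi|\le C_1/s_I\}&\text{otherwise},\end{cases}
\]
and $S':=(S\setminus B_\rho)\cup\bigcup_IS_I$. Almost surely no $V_\xi$ vanishes on $\bigcup_I\overline I\setminus S'$. On this set we define $u'$ by $\exp(2\pi i\,\xi\cdot u')=V_\xi/|V_\xi|$, and outside the cubes we put $u':=u$.

On a quiet unit cube, all the maps $w_J$ involved are liftings of $u$, so that $u'=Tw_I$ modulo $\Lat$. All cubes meeting $\{|x|\ge\rho-1\}$ are unit cubes. It follows that $(u',S')$ is a configuration, that $u'=u$ outside $B_\rho\cup S'$, and that $S\setminus B_{\rho-1}\subset S'$. In particular the elastic energy does not increase outside $B_\rho$. By minimality,
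\begin{equation}\label{e:comp}
\F(B_\rho)\le\F(\mathcal A)+\sum_I\mathcal C_I,\qquad
\mathcal C_I:=\int_{I\setminus S'}W(\nabla u')+\big|\{\dist(\cdot,S_I)<1\}\big| .
\end{equation}

\medskip
\noindent\emph{Step 4: the cost of each cube.} Let $I$ be a quiet unit cube. The maps $x\mapsto x+t(x)z$, $|z|\le1$, are uniformly bi-Lipschitz. Hence $\mathcal C_I\lesssim\min_Q\int_{3I}|\nabla w_I-Q|^2\lesssim m_I$, by Lemma~\ref{l:unit}. If $I$ is not quiet and $\ell_I\le8$, then $\mathcal C_I\lesssim1\lesssim m_I$.

Let $I$ be quiet with $\ell_I\ge2$. If $I$ and all the cubes touching it are inner, then $u'=v_I$ on $I$. Otherwise $\beta_I\lesssim1$, so the relevant widths $s_J$ are comparable to $\ell_I$. Then \eqref{e:local} and \eqref{e:match} give $|\nabla u'-\nabla v_I|\lesssim\gamma_I/\ell_I$, and in this case $\beta_I^2\lesssim m_I$. Apart from the terms in \eqref{e:pieces}, the quiet cubes thus cost at most $C\F(\mathcal A)+C_\delta r^{n-2}\beta'^2$ in total.

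For the remaining cubes we use that, at each point $x$ of a cube $J$ with $\ell_J\ge2$,
\begin{equation}\label{e:prob}
\mathbb P(|V_\xi(x)|\le y)\lesssim y^2\qquad\text{for all }y>0 .
\end{equation}
Indeed, if the cutoff functions of the wild cubes add up to at least $\frac12$ at $x$, one of them is bounded below, and \eqref{e:prob} follows by conditioning on the other coefficients. Otherwise $J$ is tame, the sum of the tame terms has modulus at least $1$, and $|V_\xi(x)|\ge\frac12$.

Now let $I$ be not quiet, with $\ell_I\ge16$. On $I\setminus O_I$ we have $\nabla u'=\nabla v_I$. The unit neighborhood of $O_I$ has measure at most $C\ell_I^{n-1}s_I$. If $s_I\le1$, then $S_I=O_I$, and this set costs at most $C\ell_I^{n-1}$. If $s_I>1$, then $\gamma_I/\ell_I\lesssim1/s_I$. In this case \eqref{e:local} gives
\[
|\nabla u'-\nabla v_I|\lesssim\frac1{s_I\min_\xi|V_\xi|}\quad\text{on }I,
\]
and shows that $|V_\xi|$ is $C/s_I$-Lipschitz on the unit neighborhood of $I$. In particular $\min_\xi|V_\xi|\lesssim1/s_I$ within distance $1$ of $S_I$. By \eqref{e:prob}, in both cases
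\[
\mathbb E\,\mathcal C_I\lesssim\int_I\operatorname{d}(\nabla v_I)^2+\ell_I^{n-1}\,\frac{\log(2+s_I)}{s_I}.
\]
The last term, the energy of a wall of dislocations with spacing $s_I$, is at most
\[
C\ell_I^{n-2}\beta_I\log(2+\ell_I/\beta_I)\lesssim\ell_I^{n-2}\beta_I\,L(\ell_I,m_I)=m_I\ell_I^{n-2}.
\]
We conclude by taking expectations in \eqref{e:comp} and using \eqref{e:budget} and \eqref{e:pieces}.
\end{proof}

\begin{remark}
The logarithm lost in the last step is the one gained in Theorem~\ref{t:log}. This cancellation keeps the coefficient of $\F(B_r)$ small uniformly in $r$.
\end{remark}

\section{Energy decay and convergence of the defects}\label{s:proofs}

\begin{proposition}\label{p:decay}
There is $C_*>0$ such that, for every $\theta=2^{-k}$ with $k\ge1$, there are $\bar\beta_\theta,R_\theta,C_\theta>0$ with the following property. Let $(u,S)$ be a minimizer in $\Omega\supset B_R$, with $R\ge R_\theta$ and $\F(B_R)\le R^{n-1}$. If $b(w;B_R)\le\bar\beta_\theta$, then
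\[
\F(B_{\theta R})\le C_*\theta^n\F(B_R)+C_\theta R^{n-2}\,b(w;B_R)^2 .
\]
\end{proposition}

\begin{proof}
Fix $\delta$ so that $C\delta\le2^{-n-1}$ in Proposition~\ref{p:cacc}. Choose $\bar\beta_\theta\le1$ so that the assumption on $w$ implies $b(w;B_r)\le\beta_\delta$ for $\theta R\le r\le R$. Suppose that, for every $j$, the statement fails with $R_\theta=j$ and $C_\theta=jC_*\theta^n$. We label the counterexamples by $j$ and set
\[
b_j:=b(w_j;B_{R_j}),\qquad D_j^2:=R_j^{-n}\F_j(B_{R_j})+jR_j^{-2}b_j^2 .
\]
Then $0<D_j\to0$, $b_j=o(R_jD_j)$, and
\begin{equation}\label{e:contra}
\F_j(B_{\theta R_j})>C_*(\theta R_j)^nD_j^2 .
\end{equation}
By \eqref{e:FJM} there are affine maps $p_j$ with gradients $Q_j\in\SO(n)$ such that
\[
v_j(y):=\frac{(w_j-p_j)(R_jy)}{R_jD_j}
\]
satisfies $\|v_j\|_{W^{1,q}(B_1)}\lesssim1$. Along a subsequence, $Q_j\to Q$, and $v_j\to v$ weakly in $W^{1,q}$ and strongly in $L^1$. Put $X_j(y):=A_j(R_jy)-Q_j$. Since $b_j=o(R_jD_j)$, we have $X_j/D_j\rightharpoonup\nabla v$ in $L^q(B_1)$.

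Let $Y_j:=\{y\in B_1:|X_j|\le D_j^{1/2}\}$, so that $|B_1\setminus Y_j|\to0$. For large $j$ the strain does not vanish on $R_jY_j$, so this set lies in the region where $W$ is integrated. Given $\phi\in C_c^\infty(B_1;\R^n)$, we compare $u_j$ with $u_j\pm tR_j\phi(\cdot/R_j)$, keep $S_j$ fixed, and let $t\to0$. By \eqref{e:W},
\[
\Big|\int_{Y_j}DW(Q_j+X_j):\nabla\phi\Big|\le C_\phi\int_{B_1\setminus Y_j}\operatorname{d}(Q_j+X_j)\le C_\phi D_j|B_1\setminus Y_j|^{1/2}.
\]
Dividing by $D_j$ and passing to the limit, we get $\int_{B_1}D^2W(Q)[\nabla v,\nabla\phi]=0$. By \eqref{e:W} we have $D^2W(Q)[X,X]\gtrsim|Q^TX+X^TQ|^2$, so this system with constant coefficients satisfies the Legendre--Hadamard condition uniformly in $Q$. Interior regularity gives $|\nabla v|\lesssim1$ on $B_{1/2}$.

Consequently, after adding $R_jD_jv(0)$ to $p_j$, we have for large $j$
\[
b(w_j;B_r)+\fint_{B_r}|w_j-p_j|\lesssim rD_j\qquad\text{for }r=2^{-i}R_j,\quad 1\le i\le k .
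\]
By Proposition~\ref{p:cacc}, the numbers $f_i:=(2^{-i}R_j)^{-n}\F_j(B_{2^{-i}R_j})$ satisfy $f_{i+1}\le\frac12f_i+CD_j^2$. Since $f_1\le2^nD_j^2$, we get $f_k\le(2^n+2C)D_j^2$, with $C$ independent of $k$ and $C_*$. This contradicts \eqref{e:contra} for $C_*:=2^n+2C$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

Write $\Phi(r):=r^{2-n}\F(B_r)$, and suppose that $\Phi(R)\le\eta_0\log R$, with $\eta_0\le1$ and $R$ large. By \eqref{e:basic} and \eqref{e:log}, there are a dimensional constant $c\in(0,1)$ and a map $w$ with
\[
b(w;B_{cR})\lesssim\Phi(R)/\log R\le\eta_0 .
\]
In particular $b(w;B_{cR})^2\lesssim\eta_0\Phi(R)$. Fix $\theta$ with $2C_*\theta\le c^{n-1}$ and set $\vartheta:=c\theta$. If $\eta_0$ is small and $R$ exceeds a constant $R_0$, Proposition~\ref{p:decay} in $B_{cR}$ yields
\[
\F(B_{\vartheta R})\le\big(C_*\theta^n+CC_\theta\eta_0\big)\F(B_R)\le\vartheta^{n-1}\F(B_R).
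\]
We enlarge $R_0$ so that $\vartheta R_0\ge2$ and $\vartheta\log R\le\log(\vartheta R)$ for $R\ge R_0$. Then $\Phi(\vartheta R)\le\eta_0\log(\vartheta R)$, and the argument can be repeated.

Starting from any $R\ge2$ with $\Phi(R)\le\eta_0\log R$, we thus reach a radius $r\in[2,R_0]$ with
\[
\F(B_r)\le\eta_0R_0^{n-2}\log R_0<|B_1|,
\]
provided that $\eta_0$ is small. The core term of the energy then forces $0\notin S$. The iteration also gives $\F(B_r)\lesssim(r/R)^{n-1}\F(B_R)$ for $1\le r\le R$. The theorem follows with $\eta:=2^{1-n}\eta_0$, by applying these conclusions in $B_{R/2}(x)$ for each $x\in B_{R/2}$. \qed

\subsection{Proof of Theorem~\ref{t:limit}}

We return to the original variables, and write $\widetilde A_j,Z_j,\chi_j,e_j$ for the functions of Section~\ref{s:potentials}. The quantity $b$ becomes
\[
b_j(w;B_r)=\frac r{\eps_j}\Big(\fint_{B_r}\big(|A_j-\nabla w|+Z_j\big)^q\Big)^{1/q}.
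\]

\medskip
\noindent\emph{Step 1: compactness.} Along a subsequence, the measures $e_j\,dx/(\eps_j^2|\log\eps_j|)$ converge weakly$^*$ to a measure $\nu$ with $\nu(\Omega)\le M$. By \eqref{e:basic} and $q<2$, we have $Z_j/\eps_j\to0$ in $L^q_{\rm loc}$. Thus $\eps_j^{-1}\curl A_j$ and $\mu_j:=\eps_j^{-1}\curl\widetilde A_j$ have the same distributional limits.

For a fixed cube $I$ with $61I\Subset\Omega$, the logarithm in Theorem~\ref{t:log} is $(1+o(1))|\log\eps_j|$. By \eqref{e:jac}, the $\mu_j$ are locally bounded in the dual of $C^{0,1/4}$, and
\[
\limsup_j\Big|\int\zeta\,\mu_j\Big|\lesssim\nu(61I)\|\zeta\|_\infty\qquad\text{for }\zeta\in C_c^\infty(3I).
\]
Hence a subsequence converges to a measure $\mu$, and a partition of unity on small cubes gives $|\mu|(\Omega)\lesssim M$. On a ball $B\Subset\Omega$ of radius $r$, the embedding $W^{1,2n}_0(B)\subset C^{0,1/4}$ is compact, so $\mu_j\to\mu$ strongly in $W^{-1,q}(B)$. Since $\|\mu\|_{W^{-1,q}(B)}\lesssim r^{1/2}|\mu|(B)$, estimate \eqref{e:Poinc} provides maps $w_j$ with
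\begin{equation}\label{e:blimit}
\limsup_jb_j(w_j;B)\lesssim r^{2-n}|\mu|(B).
\end{equation}

\medskip
\noindent\emph{Step 2: convergence of the defect sets.} Fix $\theta$ with $C_*\theta\le2^{1-n}$. By \eqref{e:blimit} and Proposition~\ref{p:decay}, there is $\beta_0>0$ such that, for $B_r(x)\Subset\Omega$,
\[
|\mu|(B_r(x))\le\beta_0r^{n-2}\quad\Longrightarrow\quad\nu(\overline B_{\theta r/2}(x))\le(\theta/2)^{n-1}\nu(\overline B_r(x)).
\]
Indeed, the last term in Proposition~\ref{p:decay} is $O(\eps_j^2)$ in the original variables, and it disappears after division by $\eps_j^2|\log\eps_j|$.

Suppose that $\limsup_{r\to0}r^{2-n}|\mu|(B_r(x))<\beta_0$. Iterating, we find $r^{2-n}\nu(\overline B_r(x))\to0$. Theorem~\ref{t:main} then applies in some fixed ball $B_r(x)$ for all large $j$. Hence $S_j\cap B_{r/2}(x)=\emptyset$ and $x\notin\Sigma$.

This applies in particular at every point of $\Omega\setminus\Sigma$, which gives the second assertion in (i). The first one holds because $\mu$ vanishes on any ball which is free of defects for infinitely many $j$. We have also shown that $\limsup_{r\to0}r^{2-n}|\mu|(B_r(x))\ge\beta_0$ at \emph{every} point of $\Sigma$. The standard density theorem gives $\Hs\llcorner\Sigma\le C|\mu|$.

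\medskip
\noindent\emph{Step 3: rectifiability.} Let $B$ and $w_j$ be as in \eqref{e:blimit}, fix $\xi\in\Xi$, and set
\[
z_j:=\chi_j\exp\big(2\pi i\,\xi\cdot(u_j-w_j)/\eps_j\big).
\]
By \eqref{e:phase}, these functions are bounded in $W^{1,q}(B)$, and a subsequence converges weakly to some $z\in W^{1,q}(B;\mathbb S^1)$. We have
\[
\operatorname{Im}(\bar z_j\nabla z_j)=2\pi\chi_j^2\,\eps_j^{-1}\,\xi\cdot(A_j-\nabla w_j).
\]
Since $z_j\to z$ and $\chi_j\to1$ in $L^{2n}(B)$, we obtain $\curl\operatorname{Im}(\bar z\nabla z)=2\pi\,\xi\cdot\mu$. By \cite{ABO}, the distributional Jacobian of a map in $W^{1,1}(B;\mathbb S^1)$ is dual to $\pi$ times the boundary of an integer rectifiable current. In our case this boundary has finite mass, so it is itself integer rectifiable, by the boundary rectifiability theorem. Thus $|\mu|$ is concentrated on a countably $\Hs$-rectifiable set, and by Step~2 this set contains $\Hs$-almost all of $\Sigma$. \qed

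\begin{remark}
Letting $R\to\infty$ in \eqref{e:morrey} gives a Liouville theorem. A minimizer in $\R^n$ which satisfies the hypothesis of Theorem~\ref{t:main} for arbitrarily large $R$ has $S=\emptyset$, and $\nabla u$ is a constant rotation.
\end{remark}

\end{document}
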